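\documentclass[letterpaper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\BR}{\mathbb R}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CI}{\mathcal I}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\wh}{\widehat}
\newcommand{\nid}{\noindent}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\inn}{inn}

\begin{document}
\title[Crossed homomorphisms]{Crossed homomorphisms on finite index subgroups of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be an arbitrary finite index subgroup of the mapping class group of a surface of genus $g\geq 3$, and let $V$ be a non-trivial irreducible algebraic representation of $\Sp_{2g}$. We show that $H^1(\Gamma,V)$ does not depend on $\Gamma$. This is the analog of Ivanov's conjecture for non-trivial symplectic coefficients. We deduce that the Birman exact sequence does not virtually split in genus $3$, the case left open by Chen and Salter, and that the Franchetta conjecture holds up to torsion on every finite unramified cover of moduli space.
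\end{abstract}
\maketitle

\section{Introduction}

Fix an oriented surface $X$ of genus $g\geq 3$ with $n$ punctures and $b$ boundary components, and write $\Mod(X)$ for its pure mapping class group. Let $\wh X$ be the closed surface obtained by filling in the punctures and the boundary, and put $H=H_1(\wh X,\BR)$. Every algebraic representation $V$ of $\Sp(H)$ is then a representation of $\Mod(X)$. Hain \cite[Proposition 5.2]{Hain} deduced from Johnson's work that for irreducible $V$,
\begin{equation}\label{values}
\dim H^1(\Mod(X),V)=\begin{cases} n+b & V=H,\\ 1 & V=\Lambda^3H/H,\\ 0&\text{otherwise.}\end{cases}
\end{equation}
All of these classes come from Johnson homomorphisms. We ask whether a subgroup of finite index can carry any others.

\begin{question}\label{q1}
Let $\Gamma\leq\Mod(X)$ have finite index. Is the restriction map $H^1(\Mod(X),V)\to H^1(\Gamma,V)$ an isomorphism?
\end{question}

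\nid For trivial $V$, a positive answer is a conjecture of Ivanov \cite{Iv}. For general $V$, the results we know of all place a condition on $\Gamma$. Hain \cite{Hain} gave a positive answer when $\Gamma$ contains the Torelli group $\CI$. It follows from work of Putman \cite{Put} that it is enough for $\Gamma$ to contain the Johnson kernel, and from work of Ershov and He \cite{EH} that any term of the lower central series of $\CI$ will do. In all of these cases $\CI$ acts on $\Mod(X)/\Gamma$ through a nilpotent group. We remove the condition on $\Gamma$.

\begin{theorem}\label{theorem1}
Let $X$ have genus $\geq 3$, and let $V$ be a non-trivial irreducible algebraic representation of $\Sp(H)$. For every finite index subgroup $\Gamma\leq \Mod(X)$, the map $H^1(\Mod(X),V)\to H^1(\Gamma,V)$ is an isomorphism.
\end{theorem}

\nid We neither use nor prove the case of trivial coefficients. Theorem \ref{theorem1} will follow from a vanishing theorem for the full group.

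\begin{theorem}\label{theorem2}
Let $X$ be closed of genus $\geq 3$, let $V$ be as above, and let $U$ be a non-trivial irreducible real representation of $\Mod(X)$ with finite image. Then $H^1(\Mod(X),V\otimes U)=0$.
\end{theorem}

We give three applications, in all of which $X$ is closed. The first concerns the Birman exact sequence
$$1\to\pi_1(X,\star)\to\Mod(X,\star)\to\Mod(X)\to 1.$$
In genus $2$, a Weierstrass point splits this sequence over a subgroup of finite index. Chen and Salter \cite{CS}, repairing an argument of Mess \cite{Mess}, showed that no such splitting exists when $g\geq4$. We settle the remaining genus, with a proof that works for all $g\geq 3$.

\begin{theorem}\label{theorem3}
If $g\geq3$, the Birman exact sequence does not split over any finite index subgroup of $\Mod(X)$.
\end{theorem}

For a group $G$, let $vb_1(G)$ be the supremum of the first Betti numbers of its finite index subgroups.

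\begin{theorem}\label{theorem4}
If $g\geq 3$ then $vb_1(\CI)=b_1(\CI)+vb_1(\Mod(X))$. In particular, Ivanov's conjecture for $X$ holds if and only if all finite index subgroups of $\CI$ have the same first Betti number.
\end{theorem}

The last application was proved in \cite{Hain} for the covers given by level structures.

\begin{theorem}\label{theorem5}
Let $g\geq3$, let $\Gamma\leq\Mod(X)$ be torsion free of finite index, and let $\mathcal M$ be the quotient of Teichm\"uller space by $\Gamma$. The Jacobian of the universal curve has only finitely many points over the function field of $\mathcal M$. Hence the canonical bundle generates a finite index subgroup of the Picard group of the generic fiber.
\end{theorem}

\subsection{The role of homological representations}
A \emph{homological representation} is the action of a group of liftable mapping classes on the first homology of a finite cover. Hadari \cite{Had} compares these representations with the Johnson homomorphism. He tests both on curve pushing maps, looks for a push that the cover does not see and the Johnson homomorphism does, and spreads the conclusion using irreducibility under the symplectic group.

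Our argument also involves curve pushing maps and irreducibility. A new class in $H^1(\Gamma,V)$, restricted to curve pushing maps, would give a representation of the symplectic group that is a quotient of the new homology of a finite cover. We show that such a quotient can only be a trivial representation, and irreducibility of $V$ then disposes of it. We do not use the theorems of \cite{Had}.

The passage from finite index subgroups to finite covers through pushing subgroups is due, for trivial coefficients, to Putman and Wieland \cite{PW}. The trivial quotients just mentioned are the subject of their conjecture, which Landesman and Litt \cite{LL} proved for regular covers of degree less than $g^2$. Our argument does not need to exclude these quotients, which is why it applies to every $\Gamma$.

\subsection{Sketch of proof of Theorem \ref{theorem2}}
A crossed homomorphism gives an affine action of $\Mod(X)$ on $W=V\otimes U$. Each Dehn twist acts as the product of a unipotent map and a map of finite order. In Section \ref{affine} we attach to two curves $a,b$ a vector $\delta(a,b)\in W$. It measures the failure of the finite order part of $T_a$ to commute with the unipotent part of $T_b$. We reduce the theorem to showing that $\delta(a,b)=0$ when $a$ and $b$ meet once.

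Take a non-separating curve $c$ disjoint from $a$ and $b$. In Section \ref{push} we restrict the affine action to the stabilizer of $c$ and apply the result on covers from Section \ref{covers}. It follows that $\delta(a,b)$ is fixed by the maps that push $c$, acting on the factor $U$ alone. In Section \ref{proof}, a braid relation shows that $T_a$ fixes $\delta(a,b)$ in the same sense, and this forces $\delta(a,b)=0$.

\section{The symplectic group and the Johnson homomorphism}\label{facts}

Algebraic representations of $\Sp(H)$ are real and finite dimensional throughout. They are semisimple, and the irreducible ones are absolutely irreducible. Finite index subgroups of $\Sp(2g,\BZ)$ are Zariski dense in $\Sp(H)$. We use these facts, and the basic theory of mapping class groups from \cite{FM}, without comment. We also require the following results, the last three only for the applications.

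\begin{enumerate}
\item[(F1)] Let $f$ be a pseudo-Anosov map of a closed surface, with orientable invariant foliations and dilatation $\lambda$. On first homology $f$ has a simple eigenvalue of modulus $\lambda$, and its other eigenvalues have smaller modulus \cite[Theorem 5.3]{McM}.

\item[(F2)] Let $X$ be closed with $g\geq3$. Then $\CI$ is finitely generated and $H_1(\CI,\BR)\cong\Lambda^3H/H$ \cite{J2,J3}. The Johnson homomorphism $\tau$, from the Torelli subgroup of $\Mod(X,\star)$ to $\Lambda^3H$, extends to a crossed homomorphism on $\Mod(X,\star)$ \cite{Mor}.

\item[(F3)] The homomorphism $\tau$ sends the push of $\star$ along a loop $u$ to $\pm\omega\wedge[u]$, where $\omega\in\Lambda^2H$ is the symplectic element. Let $X'\subset X$ be a subsurface with one boundary component, which contains $\star$, and with symplectic element $\omega'$. Then $\tau$ sends the push of $\partial X'$ along a loop $u$ in $\wh{X'}$ to $\pm\omega'\wedge[u]$ \cite{J1}. The signs depend only on conventions.

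\item[(F4)] Let $g\geq3$ and let $\Delta\leq\Sp(2g,\BZ)$ have finite index. Every finite dimensional representation of $\Delta$ over $\BQ$ is algebraic on a finite index subgroup \cite[\S16]{BMS}. For $i=1,2$ and $V$ irreducible and non-trivial, $H^i(\Delta,V)=0$. Moreover $H^1(\Delta,\BR)=0$, and $H^2(\Sp(2g,\BZ),\BR)\to H^2(\Delta,\BR)$ is an isomorphism (\cite{Bor}, with the range given in \cite{Tsh}).
\end{enumerate}

\section{Symplectic quotients of homological representations}\label{covers}

Let $Z$ be a surface of genus $h\geq2$ with finitely many punctures and no boundary, and let $p\in Z$. The next lemma is related to the theorem of Boggi and Looijenga \cite{BL} on endomorphisms of the Jacobian of a very general cover. The proof is different.

\begin{lemma}\label{coverlemma}
Let $K\leq\pi_1(Z,p)$ have finite index, and let $G_0\leq\Mod(Z,p)$ be a finite index subgroup that preserves $K$. Let $L$ be an algebraic representation of $\Sp(H_1(\wh Z,\BR))$ with no non-zero fixed vector. Then every $G_0$-equivariant homomorphism $\theta:K\to L$ factors through an $\Sp$-equivariant linear map $H_1(\wh Z,\BR)\to L$.
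\end{lemma}

\begin{proof}
Let $Y\to Z$ be the cover corresponding to $K$, and view $\theta$ as a linear map on $H_1(Y,\BR)$. By Zariski density, no non-zero vector of $L$ has a finite $G_0$-orbit. So $\theta$ kills the loops around the punctures of $Y$, and descends to $H_1(\wh Y,\BR)$. Let $B$ be the kernel of the surjection $H_1(\wh Y,\BR)\to H_1(\wh Z,\BR)$. It suffices to show that $\theta(B)=0$, as equivariance under $\Sp$ then follows from Zariski density.

Choose a pseudo-Anosov map $f$ of $\wh Z$ with orientable foliations. It has infinitely many periodic points. After conjugating and taking a power, we may assume that $f$ fixes $p$ and the punctures, and represents an element of $G_0$. Let $\lambda$ be its dilatation. The action of $f$ on $K$ is induced by a lift to the branched cover $\wh Y$. This lift is again pseudo-Anosov, with orientable foliations and dilatation $\lambda$. Apply (F1) to both maps. The one eigenvalue of modulus $\lambda$ on $H_1(\wh Y,\BR)$ already occurs on $H_1(\wh Z,\BR)$. Thus the spectral radius of $f$ on $B$, and so on $\theta(B)$, is less than $\lambda$.

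Suppose that $\theta(B)\neq0$. Being $G_0$-invariant, it contains an irreducible algebraic representation, with highest weight $\mu_1\geq\dots\geq\mu_h\geq0$ and $\mu_1\geq1$. List the eigenvalues of $f$ on $H_1(\wh Z,\BR)$ as $\lambda_1^{\pm1},\dots,\lambda_h^{\pm1}$, where $\lambda=|\lambda_1|\geq\dots\geq|\lambda_h|\geq1$. Then $\prod_i\lambda_i^{\mu_i}$ is an eigenvalue of $f$ on $\theta(B)$ of modulus at least $\lambda$, a contradiction.
\end{proof}

\section{Dehn twists in affine actions}\label{affine}

In this section and the next, $X$ is closed of genus $\geq 3$ and $V$ is a non-trivial irreducible algebraic representation of $\Sp(H)$. We fix an irreducible real representation $q:\Mod(X)\to\GL(U)$ whose image has finite order $m$, and set $W=V\otimes U$. The subspaces of $W$ invariant under $\ker q$ are those of the form $V\otimes U_1$. So $W$ is irreducible under $\Mod(X)$.

Fix a crossed homomorphism $z:\Mod(X)\to W$. It defines a representation $\rho$ on $W\oplus\BR$ by
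$$\rho(f)(w,t)=(fw+tz(f),\,t).$$
The action on the hyperplane $t=1$ is an affine action on $W$. It has a fixed point if and only if $z$ is a coboundary.

Let $\fg$ be the Lie algebra of all maps
$$(w,t)\mapsto((\xi\otimes1)w+tv,\,0),\qquad \xi\in\fsp(H),\ v\in W.$$
We identify the ideal $\xi=0$ with $W$, so that $\fg/W=\fsp(H)$. Conjugation by $\rho$ is an action of $\Mod(X)$ on $\fg$. It induces the given action on $W$ and the adjoint action on $\fsp(H)$.

Let $a$ be a simple closed curve. The map $\rho(T_a^m)$ is unipotent, so we may define
$$N_a=\tfrac1m\log\rho(T_a^m)\in\fg,\qquad S_a=\rho(T_a)\exp(-N_a).$$
Both are polynomials in $\rho(T_a)$. We have $S_a^m=1$, and $S_a$ acts on $W$ as $1\otimes q(T_a)$. Conjugation by $S_a$ is therefore trivial on $\fg/W$, and for any curve $b$,
$$\delta(a,b):=S_aN_bS_a^{-1}-N_b\in W.$$
Clearly $\delta(a,b)=0$ if $T_a$ and $T_b$ commute.

\begin{lemma}\label{defect}
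Suppose that $a$ and $b$ meet transversely in one point. Let $P\leq H$ be the span of their classes, and let $\delta=\delta(a,b)$.
\begin{enumerate}
\item If $T_a$ and $T_b$ preserve an affine subspace $w+W_1$ of $W$, then $\delta\in W_1$.
\item Every mapping class that commutes with $T_a$ and $T_b$ fixes $\delta$. Consequently $\delta\in V^{\Sp(P^\perp)}\otimes U$.
\item If $1\otimes q(T_a)$ fixes $\delta$, then $\delta=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The operator $\delta$ lies in the algebra generated by $\rho(T_a)$ and $\rho(T_b)$. So it preserves the span of $(w,1)$ and $W_1$. It sends $(w,1)$ to $(\delta,0)$.

(2) The first statement holds for the same reason. For the second, consider the elements of $\ker q$ supported away from $a\cup b$. Their image is Zariski dense in $\Sp(P^\perp)$.

(3) We have $m\delta=\sum_{i=0}^{m-1}S_a^i\,\delta\,S_a^{-i}=S_a^mN_bS_a^{-m}-N_b=0$.
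\end{proof}

\begin{prop}\label{prop1}
Suppose that $\delta(a,b)=0$ whenever $a$ and $b$ meet once. Then either $z$ is a coboundary or $q$ is trivial.
\end{prop}

\begin{proof}
The Lickorish generators of $\Mod(X)$ are twists about non-separating curves $a_1,\dots,a_r$, any two of which meet at most once. Let $\fg'\leq\fg$ be the subalgebra generated by the $N_{a_i}$. By assumption, each $S_{a_i}$ commutes with all of $\fg'$. So $T_{a_i}$ acts on $\fg'$ as $\exp(\operatorname{ad}N_{a_i})$, and $\fg'$ is $\Mod(X)$-invariant. By irreducibility, $\fg'$ surjects onto $\fsp(H)$, and $\fg'\cap W$ is $W$ or $0$.

If $W\leq\fg'$, then each $S_{a_i}$ acts trivially on $W$. So $q(T_{a_i})=1$ for all $i$, and $q$ is trivial.

If $\fg'\cap W=0$, then $\fg'$ is the graph of a Lie algebra cocycle $\fsp(H)\to W$. By Whitehead's lemma, it annihilates some vector $(w,1)$. This vector is unique because $V$ is non-trivial. It is therefore fixed by $\Mod(X)$, and $z$ is a coboundary.
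\end{proof}

\section{Curve pushing maps}\label{push}

\subsection{The stabilizer of a curve}
Let $c,d$ be curves that meet once, and let $Q\leq H$ be the span of their classes. Cut $X$ along $c$ to get a surface $X_c$ with boundary components $c^+,c^-$. Let $G=\Mod(X_c)$. We let $G$ act on $V$, $U$ and $W$, and pull back $z$ and $q$, through the gluing map $G\to\Mod(X)$.

Attach a disk with center $p$ to $c^+$. The kernel $\Pi\lhd G$ of the induced map of mapping class groups is the group of maps that \emph{push the curve $c$}. Attach a punctured disk to $c^-$ as well, and call the resulting surface $Z$. It has genus $g-1\geq2$. There is a central extension
$$1\to\langle T\rangle\to\Pi\to\pi_1(Z,p)\to1,$$
where $T$ is the twist about $c^+$ \cite[\S4.2.5]{FM}. The element $T$ is central in $G$ and maps to $T_c$. The conjugation action of $G$ on $\pi_1(Z,p)$ is the natural one, through the surjection $G\to\Mod(Z,p)$.

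\subsection{Decomposing the coefficients}
Consider the elements of $\Sp(Q)$ given by $[c]\mapsto t[c]$ and $[d]\mapsto t^{-1}[d]$. Let $V_j\leq V$ be the subspace on which they act by $t^j$, and put $V_{\geq j}=\bigoplus_{i\geq j}V_i$. The stabilizer of $[c]$ in $\Sp(H)$ is the semidirect product of $\Sp(Q^\perp)$, which preserves each $V_j$, and a unipotent group whose Lie algebra raises $j$. This gives the following.

\begin{enumerate}
\item $G$ preserves each $V_{\geq j}$. It acts on $V_{\geq j}/V_{\geq j+1}\cong V_j$ through its action on $H_1(\wh Z,\BR)\cong Q^\perp$. In particular, $\Pi$ acts trivially on these quotients.
\item Every vector of $V$ fixed by $T^m$ lies in $V_{\geq0}$. Indeed, such a vector is killed by the raising operator of $\fsp(Q)\cong\mathfrak{sl}_2$.
\end{enumerate}

Write $V_0=F\oplus F'$, where $F$ is the space of $\Sp(Q^\perp)$-fixed vectors in $V_0$ and $F'$ is its invariant complement. Similarly write $U=U^\Pi\oplus U'$, where $U'$ is the unique $\Pi$-invariant complement. Both $U^\Pi$ and $U'$ are $G$-invariant, since $\Pi$ is normal.

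\begin{lemma}\label{mainlemma}
The affine action of $G$ preserves a translate of
$$W_1=(V\otimes U^\Pi)\oplus\big((F\oplus V_{\geq1})\otimes U'\big).$$
\end{lemma}

\begin{proof}
Let $W'=V\otimes U'$, and let $z':G\to W'$ be the corresponding component of $z$. We must change $z'$ by a coboundary so that it takes values in $(F\oplus V_{\geq1})\otimes U'$. By (1), every composition factor of $W'$ under $\Pi$ occurs in $U'$. Hence
\begin{equation}\label{nofix}
\text{no subquotient of the $\Pi$-module $W'$ has a non-zero $\Pi$-fixed vector.}
\end{equation}

\nid\underline{Claim 1:} We may assume that $z'$ takes values in $V_{\geq0}\otimes U'$.

Since $T$ is central, $(f-1)z'(T)=(T-1)z'(f)$ for all $f\in G$. So the class of $z'(T)$ in $W'/(T-1)W'$ is fixed by $G$, and vanishes by \eqref{nofix}. After subtracting a coboundary we have $z'(T)=0$. The same identity now shows that $z'(f)$ is fixed by $T$, and hence by $T^m$. The claim follows from (2).

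\medskip
Let $L=F'\otimes U'$, regarded as the quotient of $V_{\geq0}\otimes U'$ by $(F\oplus V_{\geq1})\otimes U'$. Let $\bar z:G\to L$ be the projection of $z'$.

\medskip
\nid\underline{Claim 2:} $\bar z$ is a coboundary.

The group $K=\Pi\cap\ker q$ is normal in $G$ and acts trivially on $L$. So $\theta=\bar z|_K$ is a homomorphism, and
$$\theta(fkf^{-1})=f\theta(k)\qquad\text{for } f\in G,\ k\in K.$$
By \eqref{nofix}, $\theta$ kills the central subgroup $K\cap\langle T\rangle$. It therefore descends to a finite index subgroup of $\pi_1(Z,p)$. As a module over $\ker(q|_G)$, the space $L$ is a sum of copies of $F'$, so Lemma \ref{coverlemma} applies. It shows that $\theta(k)$ depends only on the class of $k$ in $H_1(\wh Z,\BR)$. This class does not change when $k$ is conjugated by an element of $\Pi$. So $\theta(k)$ is fixed by $\Pi$, and $\theta=0$ by \eqref{nofix}.

The affine action of $\Pi$ on $L$ given by $\bar z$ thus factors through the finite group $\Pi/K$, and has a fixed point. This point is unique by \eqref{nofix}. Since $\Pi$ is normal, it is fixed by $G$. This proves Claim 2, and the lemma follows by lifting the coboundary to $V_{\geq 0}\otimes U'$.
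\end{proof}

\section{Proof of Theorems \ref{theorem1} and \ref{theorem2}}\label{proof}

\begin{proof}[Proof of Theorem \ref{theorem2}]
Let $a,b$ meet once, and let $P$ and $\delta$ be as in Lemma \ref{defect}. By Proposition \ref{prop1}, it is enough to prove that $\delta=0$. Choose curves $c,d$ that meet once and are disjoint from $a\cup b$, and use the notation of Section \ref{push}.

Since $T_a$ and $T_b$ come from $G$, Lemmas \ref{defect} and \ref{mainlemma} give
$$\delta\in W_1\cap\big(V^{\Sp(P^\perp)}\otimes U\big).$$
We have $Q\leq P^\perp$, so $V^{\Sp(P^\perp)}\leq V_0$. Write $H=P\oplus Q\oplus R$ as an orthogonal sum. Then $R\neq0$, because $g\geq3$. In $\fsp(H)\cong\operatorname{Sym}^2H$ we therefore have $[P\cdot R,\,Q\cdot R]=P\cdot Q$, so $\fsp(P^\perp)$ and $\fsp(Q^\perp)$ generate $\fsp(H)$. As $V$ is irreducible and non-trivial, $F\cap V^{\Sp(P^\perp)}=0$. We conclude that
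\begin{equation}\label{pushfixed}
\delta\in V\otimes U^\Pi.
\end{equation}

Let $J\leq\Mod(X)$ be the group of all $f$ such that $1\otimes q(f)$ fixes $\delta$. By \eqref{pushfixed}, $J$ contains the image of $\Pi$. It also contains $T_d$. Indeed, by Lemma \ref{defect}(2), $\delta$ is fixed both by $T_d$ and by the action of $T_d$ on the factor $V$ alone.

Join $a$ to the side $c^+$ of $c$ by an embedded arc that misses $d$ and whose interior misses $a\cup c$. Let $a'$ be the band sum of $a$ and $c$ along this arc. Then $a'$ is disjoint from $a$ and meets $d$ once. The curves $a$ and $a'$ become isotopic when $c^+$ is capped off, so $\psi=T_{a'}T_a^{-1}$ is a curve pushing map and lies in $J$. Substitute $T_{a'}=\psi T_a$ into the braid relation $T_{a'}T_dT_{a'}=T_dT_{a'}T_d$. Since $T_a$ commutes with $\psi$ and $T_d$, we get
$$T_a=(T_d\psi T_d)(\psi T_d\psi)^{-1}\in J.$$
Lemma \ref{defect}(3) now gives $\delta=0$.
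\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem1}]
Write $M=\Mod(X)$. Restriction to a finite index subgroup is injective on cohomology with coefficients in $V$, so we may assume that $\Gamma$ is normal. Suppose first that $X$ is closed. Shapiro's lemma gives
$$H^1(\Gamma,V)\cong H^1(M,V\otimes\BR[M/\Gamma]).$$
The trivial representation occurs once in $\BR[M/\Gamma]$, and by Theorem \ref{theorem2} the other summands contribute nothing.

In general, we must show that the finite group $M/\Gamma$ acts trivially on $H^1(\Gamma,V)$. We argue by induction, first replacing the boundary components by punctures and then forgetting the punctures, one at a time. Each step is a surjection $M\to\bar M$ whose kernel $A$ acts trivially on $V$. If $\bar\Gamma$ is the image of $\Gamma$, we have an $M$-equivariant exact sequence
$$0\to H^1(\bar\Gamma,V)\to H^1(\Gamma,V)\to\Hom_\Gamma(A\cap\Gamma,V).$$
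By induction, $M$ acts trivially on the first term. If $A$ is generated by a boundary twist then it is central, and the last term is $0$. If $A$ is a point pushing subgroup, then every element of the last term is $M$-equivariant by Lemma \ref{coverlemma}. In both cases $M/\Gamma$ acts trivially on the outer terms. Being finite, it acts trivially on the middle one.
\end{proof}

\section{Proof of Theorem \ref{theorem3}}

As in \cite{Mess} and \cite{CS}, we restrict a splitting to a handle pushing subgroup and compute an intersection number with the diagonal. The new ingredient is Claim 1 below, which comes from Theorem \ref{theorem1}.

\begin{proof}
Let $\pi=\pi_1(X,\star)$ and regard $\Mod(X,\star)$ as a subgroup of $\Aut(\pi)$. Suppose that $\sigma:\Gamma\to\Mod(X,\star)$ is a splitting over a finite index subgroup.

Choose a simple loop $\gamma$ through $\star$ that separates $X$ into a surface $X_1$ of genus $1$ and a surface $X_2$ of genus $h=g-1\geq2$. Then $\pi=A_1*_{\langle\gamma\rangle}A_2$, where $A_i=\pi_1(X_i,\star)$. Extension by the identity embeds $\Mod(X_2)$ in $\Mod(X)$, and also defines a lift $\iota:\Mod(X_2)\to\Mod(X,\star)$. For $f\in\Gamma_2:=\Gamma\cap\Mod(X_2)$, write
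$$\sigma(f)=\inn(u_f)\,\iota(f),\qquad u_f\in\pi.$$

The kernel of $\Mod(X_2)\to\Mod(\wh X_2)$ is the fundamental group of the unit tangent bundle of $\wh X_2$, and it lies in $\CI$. Let $K$ be its intersection with $\Gamma$. For $k\in K$, let $[k]\in H_1(X_2,\BR)\leq H$ be the class of the underlying loop. Let $T=T_\gamma^e$, with $e>0$, generate $K\cap\langle T_\gamma\rangle$. It is central in $\Gamma_2$. It has finite order in $H_1(K,\BZ)$, because $K$ is the fundamental group of a circle bundle with non-zero Euler number.

\medskip
\nid\underline{Claim 1:} There is a rational number $r\neq0$ such that $[u_k]=r[k]$ for all $k\in K$.

Let $C:\Lambda^3H\to H$ be the contraction, normalized so that $C(\omega\wedge x)=(g-1)x$. If $\omega_2$ is the symplectic element of $X_2$, then $C(\omega_2\wedge[k])=(g-2)[k]$. By (F2), $C\tau\sigma$ extends to a crossed homomorphism $\Gamma\to H$. By Theorem \ref{theorem1} and \eqref{values} this is a coboundary, so it vanishes on $K$. Now (F3) gives $(g-1)[u_k]=\pm(g-2)[k]$, as claimed.

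\medskip
The group $\inn(\pi)\,\iota(\Mod(X_2))$ acts on the Bass--Serre tree of our amalgam and preserves the two types of vertices. Let $v_i$ be the vertex with stabilizer $A_i$ in $\pi$. Both $v_1$ and $v_2$ are fixed by $\iota(\Mod(X_2))$.

Note that $\sigma(K)$ fixes no vertex of type $1$. Otherwise, after conjugating $\sigma$ by an element of $\pi$, it would fix $v_1$. Then every $u_k$ would lie in $A_1$, contrary to Claim 1, which holds for every splitting.

\medskip
\nid\underline{Claim 2:} After conjugating $\sigma$ by an element of $\pi$, every $u_f$ lies in $A_2$ and $\sigma(T)$ is the identity on $A_2$.

If $\sigma(T)$ had an axis, then $\sigma(K)$ would act on it by translations. This would give a homomorphism $K\to\BZ$ that is non-zero on $T$. So the fixed subtree of $\sigma(T)$ is non-empty.

The automorphism $\iota(T)$ is trivial on $A_1$ and is conjugation by $\gamma^{\pm e}$ on $A_2$. It follows that for each fixed vertex $v$, the map $\sigma(T)$ acts on the stabilizer $\pi_v$ as conjugation by a unique $w_v\in\pi_v$. If $v,v'$ are the ends of a fixed edge, then $w_v$ and $w_{v'}$ are distinct elements of the stabilizer of that edge. Distinct edges at a vertex have stabilizers that intersect trivially, so $w_v=1$ whenever $v$ lies on two fixed edges. Two such vertices cannot be adjacent, and hence the fixed subtree has diameter at most $2$.

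The group $\sigma(\Gamma_2)$ preserves this subtree, so it fixes one of its vertices. That vertex has type $2$, and we may conjugate so that it is $v_2$. Then every $u_f$ lies in $A_2$. Since $T$ is central, $\sigma(\Gamma_2)$ fixes $w=w_{v_2}$. As $\Gamma_2$ contains a pseudo-Anosov class of $X_2$, the element $w$ is conjugate in $A_2$ to a power of $\gamma$. If $w\neq1$, it stabilizes exactly one edge at $v_2$. Then $\sigma(\Gamma_2)$ fixes this edge and its endpoint of type $1$, which is impossible. So $w=1$, and the claim is proved.

\medskip
Identify $A_2$ with $\pi_1(\wh X_2\setminus\{p\},\star)$, where $p$ is the center of the capping disk. By Claim 2, restriction to $A_2$ turns $\sigma$ into a homomorphism from $K/\langle T\rangle$ to the kernel of $\Mod(\wh X_2,p,\star)\to\Mod(\wh X_2)$. This kernel is the fundamental group of the complement of the diagonal in $\wh X_2\times\wh X_2$. The group $K/\langle T\rangle$ is the fundamental group of a cover $Y\to\wh X_2$ of some finite degree $D$. We thus obtain a map
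$$(\phi_1,\phi_2):Y\to\wh X_2\times\wh X_2$$
that misses the diagonal, with $\phi_1$ homotopic to the covering map.

The braid $\iota(k)$ carries $p$ and $\star$ together along the loop underlying $k$. The braid $\inn(u_k)$ moves only $\star$, along $u_k^{\pm1}$. By Claim 1, $\phi_2^*=t\phi_1^*$ on $H^1(\wh X_2,\BQ)$, where $t=1\pm r$ is rational. Taking cup products gives $\deg\phi_2=t^2D$. By the K\"unneth formula for the class of the diagonal, the intersection number of $Y$ with the diagonal is
$$D(1-2ht+t^2).$$
This must vanish, so $t=h\pm\sqrt{h^2-1}$. That number is irrational for $h\geq2$, a contradiction.
\end{proof}

\section{Proof of Theorems \ref{theorem4} and \ref{theorem5}}

\begin{proof}[Proof of Theorem \ref{theorem4}]
Let $\Lambda_0\leq\CI$ and $\Gamma_0\leq\Mod(X)$ have finite index. First Betti numbers do not decrease on passing to finite index subgroups. So it suffices to find finite index subgroups $\Lambda\leq\Lambda_0$ and $\Gamma\leq\Gamma_0$ with $b_1(\Lambda)=b_1(\CI)+b_1(\Gamma)$.

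As $\CI$ is finitely generated, $\Lambda_0\cap\Gamma_0$ has a finite index subgroup $\Lambda$ that is normal in $\Mod(X)$. The group $\Mod(X)$ acts on $B=H_1(\Lambda,\BR)$, and $\CI$ acts through a finite group. By Selberg's lemma, there is a finite index subgroup $\Gamma\leq\Gamma_0$ that contains $\Lambda$ and has torsion free image in $\GL(B)$. Then $\Gamma\cap\CI$ acts trivially on $B$, so $H_1(\Gamma\cap\CI,\BR)=B$. Let $\Delta=\Gamma/(\Gamma\cap\CI)$. By (F4) we may shrink $\Delta$, leaving $\Gamma\cap\CI$ unchanged, so that its action on $B$ is algebraic.

For each irreducible algebraic $V$ we have the exact sequence
$$0=H^1(\Delta,V)\to H^1(\Gamma,V)\to\Hom_\Delta(B,V)\to H^2(\Delta,V)\to H^2(\Gamma,V).$$
We claim that the last map is injective. If $V$ is non-trivial, its source is $0$ by (F4). If $V=\BR$, the same sequence for $\Mod(X)$, together with (F2), shows that $H^2(\Sp(2g,\BZ),\BR)$ injects into $H^2(\Mod(X),\BR)$. The latter injects into $H^2(\Gamma,\BR)$, and the claim again follows from (F4).

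Thus $\Hom_\Delta(B,V)\cong H^1(\Gamma,V)$ for every $V$. Theorem \ref{theorem1} and \eqref{values} now give $B\cong\Lambda^3H/H\oplus H_1(\Gamma,\BR)$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem5}]
Let $\mathcal J\to\mathcal M$ be the family of Jacobians, and let $A$ be its group of rational sections. Since $\mathcal M$ is smooth, these sections are regular. Since $\Gamma$ fixes no non-zero vector of $H$, the family has no constant part, and $A$ is finitely generated by the Lang--N\'eron theorem.

The exponential sequence of $\mathcal J$ gives a homomorphism $A\to H^1(\Gamma,H_1(X,\BZ))$. The target is finitely generated, so it is finite by Theorem \ref{theorem1} and \eqref{values}. A section in the kernel has a single valued logarithm, so it can be divided by any positive integer. The resulting sections are algebraic, being components of finite \'etale covers of $\mathcal M$. Thus every element of the kernel is infinitely divisible in $A$, and is zero. So $A$ is finite. The line bundles of degree $0$ on the generic fiber form a subgroup of $A$, which gives the last statement.
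\end{proof}

\end{document}
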